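\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\spn}{span}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\cI}{\mathcal{I}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{observation}[theorem]{Observation}

\title{Beating Greedy for Online Matroid Intersection}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Online matroid intersection is the matroid version of online bipartite matching. The ground set of an arbitrary matroid is revealed in parts, in adversarial order. From each part we may select at most one element, immediately and irrevocably, and the goal is to select a large independent set. The greedy algorithm is $1/2$-competitive. The ratio $1-1/e$ of bipartite matching is known to be attainable in the fractional relaxation and in special cases, but to our knowledge no algorithm for the general problem was known to beat $1/2$.
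In this paper we give a $0.572$-competitive algorithm for all matroids. It needs no advance knowledge of the instance and makes a constant number of independence queries per element. The analysis rests on a new inequality for the greedy algorithm, which credits it for every selection that takes nothing away from the other parts.
\end{abstract}

\section{Introduction}

Many online allocation problems ask for a set that is independent in several matroids at once. The classical example is the online bipartite matching problem of Karp, Vazirani and Vazirani~\cite{KVV90}, in which the vertices of one side arrive one at a time and must be matched on arrival. Here the greedy algorithm is $1/2$-competitive, and no deterministic algorithm does better. The randomized Ranking algorithm achieves the optimal ratio $1-1/e$. Matchings are the common independent sets of two partition matroids, and offline the problem remains tractable when these are replaced by arbitrary matroids~\cite{Sch03}. A recurring question is how much of the online theory survives this replacement.

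For weighted elements arriving in random order, that is, for the secretary problem~\cite{BIK07}, the question was taken up by Feldman, Svensson and Zenklusen~\cite{FSZ22}. They showed how to combine algorithms for individual matroids into an algorithm for their intersection. Recent work has completed this program for any constant number of matroids. Singla~\cite{Sin26} proved the matroid secretary conjecture. Abdi et al.~\cite{ABH26} obtained the optimal ratio $1/e$ for one matroid and, using the preprocessing of~\cite{FSZ22}, the ratio $1/(8k^2(k+1))$ for $k$ matroids. Fotakis, Platanos and Tolias~\cite{FPT26} showed that a loss of $k^{1-o(1)}$ is unavoidable, even for partition matroids and weights in $\{0,1\}$.

In the original model of Karp, Vazirani and Vazirani, which has neither a random order nor a sample, the question has remained open. The problem here is called \emph{online matroid intersection (OMI)}. One matroid is arbitrary. The other is a partition matroid whose parts arrive in adversarial order, and we want a common independent set of large cardinality. For example, the colour classes of an edge-coloured graph arrive one by one, and we want a large forest with at most one edge of each colour. Greedy is again $1/2$-competitive. Hathcock, Jin, Patton, Sarkar and Zlatin~\cite{HJPSZ24} obtained the ratio $1-1/e$ for the \emph{fractional} problem. They also obtained it integrally for the special case of allocating items to agents whose utilities are matroid rank functions, and they left the general integral problem open. To the best of our knowledge, no ratio above $1/2$ has been known for it.

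The purpose of this paper is to show that greedy can be beaten, by a substantial margin, on every matroid.

\subsection{Overview of our results and techniques}

We first recall why the tools for matchings do not apply directly. Ranking gives every offline vertex a random priority. In matroid terms, it correlates its decisions on elements that are parallel. Online correlated selection~\cite{FHTZ22,GHH21} does the same in a different way. In a general matroid there may be no parallel elements at first. They appear only after contracting the elements selected so far, so they depend on the random choices of the algorithm. One could instead round the fractional solution of~\cite{HJPSZ24} independently in each part, but the standard analysis of this rounding gives only $1/2$.

Our algorithms do not correlate their random choices at all. Each part independently draws a random \emph{favorite} among its elements. We select the favorite if we can, and otherwise we select greedily from the same part. A very simple way of drawing the favorites already beats $1/2$.

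\begin{theorem}\label{thm:simple}
There is a $5/9$-competitive algorithm for OMI that uses one random bit per part and at most two independence queries per element.
\end{theorem}

The key step is an inequality that holds for every run of the greedy algorithm. Call a part \emph{pivotal} if the element selected from it is not spanned by the solution that greedy would have found without this part. If $A$ is the greedy solution and $P$ is the set of pivotal parts, we show in Section~\ref{sec:pivotal} that
\[
2|A|\;\ge\;|\OPT|+|P| .
\]
It therefore suffices to make many parts pivotal. The run without a part does not depend on that part's favorite. Hence the part is pivotal with good probability unless this run spans most of its candidates for the favorite. If the candidates of all parts together have large rank, then either many parts are pivotal or $A$ is large anyway. Only spans and ranks enter this argument, so it applies to every matroid.

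Choosing the candidates by water-filling leads to our main result.

\begin{theorem}\label{thm:main}
For every integer $D\ge1$ there is an algorithm for OMI that makes at most $D+1$ independence queries per element and has competitive ratio at least
\[
\frac{7-e^{-2}}{12}-\frac1D .
\]
In particular, there is a $0.572$-competitive algorithm for OMI.
\end{theorem}

Our bound falls short of $1-1/e\approx0.632$, which is the best possible ratio even for matchings~\cite{KVV90}. We do not know whether $1-1/e$ is attainable for all matroids. Our results also concern cardinality only, and they do not improve the known bounds for the weighted secretary problem.

\subsection{Further related work}

Several of our ingredients come from earlier work. Comparing a run of greedy with the run in which one vertex is deleted is standard in the analysis of Ranking~\cite{KVV90,GM08,BM08}, and Lemma~\ref{lem:monotone} is a matroid form of the monotonicity used there. Our rule for choosing candidates is a discrete version of the Balance algorithm of Kalyanasundaram and Pruhs~\cite{KP00} and of its extension to polymatroids in~\cite{HJPSZ24}. The ratio $5/9$ also arises for Balance with capacity two~\cite{KP00}, and for Ranking with two priority classes~\cite{DKR16}. The comparison with Poisson sampling in Section~\ref{sec:general} follows the correlation gap argument of Calinescu, Chekuri, P\'al and Vondr\'ak~\cite{CCPV07}.

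Wang and Wong~\cite{WW16} studied online matching with a matroid constraint on the offline vertices, and obtained the ratio $1-1/e$ under a small-bids assumption and under random arrivals. Guruganesh and Singla~\cite{GS17} beat $1/2$ by a small constant when the elements of two matroids arrive one by one in random order. If single elements arrive in adversarial order, then $1/2$ cannot be beaten even for matchings~\cite{GKMSW19}. The same is true of polynomial-time algorithms for online welfare maximization with general submodular utilities, unless $\mathrm{NP}=\mathrm{RP}$~\cite{KPV13}. Buchbinder et al.~\cite{BGHKS24} considered the arrival model of OMI when earlier selections may be changed.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} defines the model. Section~\ref{sec:pivotal} proves the inequality on pivotal parts and applies it to random favorites. Section~\ref{sec:simple} derives Theorem~\ref{thm:simple}, and Section~\ref{sec:general} extends the argument to prove Theorem~\ref{thm:main}. Appendix~\ref{app:settings} describes some specific settings covered by our results.

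\section{Preliminaries}\label{sec:prelim}

Let $M=(N,\cI)$ be a matroid with rank function $r$. The span of $X\subseteq N$ is
\[
\spn(X)=\{e\in N : r(X+e)=r(X)\},
\]
where $X+e$ and $X-e$ stand for $X\cup\{e\}$ and $X\setminus\{e\}$. We use the standard facts that $r$ is monotone and submodular, that $X\subseteq\spn(Y)$ implies $\spn(X)\subseteq\spn(Y)$, and that an independent subset of $\spn(X)$ has at most $r(X)$ elements~\cite{Sch03}.

\begin{definition}[Online matroid intersection]
An instance consists of a matroid $M=(N,\cI)$ and a partition of $N$ into parts $N_1,\dots,N_n$. It is fixed in advance and is unknown to the algorithm. The parts are revealed in the order $N_1,\dots,N_n$. When $N_i$ is revealed, the algorithm may select one of its elements, and this decision is final. The set of selected elements must be independent. The algorithm accesses $M$ through independence queries on elements revealed so far.
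\end{definition}

We fix a largest independent set $\OPT$ with at most one element in each part. An algorithm is \emph{$c$-competitive} if its output $A$ satisfies $\E[|A|]\ge c\,|\OPT|$ on every instance.

\begin{observation}\label{obs:circuit}
Let $A$ be independent, let $T\subseteq A$, and let $z\in\spn(A)\setminus A$. If $z\in\spn(A-a)$ for every $a\in T$, then $z\in\spn(A\setminus T)$.
\end{observation}

\begin{proof}
The set $A+z$ contains a unique circuit $C$, and $z\in C$. For $a\in T$ the set $A-a+z$ is dependent, so it contains $C$, and hence $a\notin C$. Thus $C-z\subseteq A\setminus T$.
\end{proof}

\section{Crediting greedy for pivotal parts}\label{sec:pivotal}

Suppose that every part $N_i$ comes with an ordering of its elements. By the \emph{greedy algorithm} we mean the following procedure.
\begin{quote}
Start with $A_0=\varnothing$. For $i=1,\dots,n$: if $N_i\subseteq\spn(A_{i-1})$, set $A_i=A_{i-1}$. Otherwise, select the first element $a_i$ of $N_i$ that is not in $\spn(A_{i-1})$, and set $A_i=A_{i-1}+a_i$. Return $A=A_n$.
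\end{quote}
For the analysis we also consider the run that skips part $j$ and uses the same orderings for all other parts. We denote its intermediate sets by $A^j_i$ and its output by $A^j$. Note that $A^j_i=A_i$ for $i<j$.

\begin{definition}
Part $j$ is \emph{pivotal} if greedy selects an element $a_j$ from it and $a_j\notin\spn(A^j)$. We let $P$ be the set of pivotal parts.
\end{definition}

The main result of this section is the following.

\begin{theorem}\label{thm:pivotal}
For every choice of the orderings, $2|A|\ge|\OPT|+|P|$.
\end{theorem}

We need two facts about skipping a part. The first says that it can only shrink the span. The second says that skipping a pivotal part changes no other decision.

\begin{lemma}\label{lem:monotone}
For every part $j$, we have $\spn(A^j)\subseteq\spn(A)$.
\end{lemma}

\begin{proof}
We show $A^j_i\subseteq\spn(A_i)$ by induction on $i$. There is nothing to prove for $i=0$, or in a step where the run without $j$ selects nothing. Suppose it selects $e$ from $N_i$. All elements preceding $e$ in $N_i$ lie in $\spn(A^j_{i-1})$, which by induction is contained in $\spn(A_{i-1})$. So either $e\in\spn(A_{i-1})$, or the full run selects $e$ as well. In both cases $e\in\spn(A_i)$.
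\end{proof}

\begin{lemma}\label{lem:noeffect}
If part $j$ is pivotal, then $A^j=A-a_j$.
\end{lemma}

\begin{proof}
We show $A_i=A^j_i+a_j$ for all $i\ge j$. This is clear for $i=j$, so let $i>j$ and assume it for $i-1$. Every element of $N_i$ that is spanned by $A^j_{i-1}$ is also spanned by $A_{i-1}$. Hence, if the run without $j$ selects nothing from $N_i$, neither does the full run.

Suppose instead that the run without $j$ selects $e$. Then the full run passes over all elements preceding $e$. Since $j$ is pivotal, $A^j+a_j$ is independent, and this set contains $A^j_{i-1}+a_j+e=A_{i-1}+e$. So the full run selects $e$ too.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pivotal}]
Let $Z$ consist of the elements of $\OPT$ that lie in parts from which greedy selects nothing. As $\OPT$ has at most one element in each part,
\begin{equation}\label{eq:Zlarge}
|Z|\ge|\OPT|-|A| .
\end{equation}
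Consider $z\in Z$. Since greedy selects nothing from the part of $z$, we have $z\in\spn(A)\setminus A$. Let $j\in P$. The part of $z$ is not $N_j$, and by Lemma~\ref{lem:noeffect} the run without $j$ also selects nothing from it. Therefore $z\in\spn(A^j)=\spn(A-a_j)$.

Observation~\ref{obs:circuit} now gives $Z\subseteq\spn(A\setminus\{a_j:j\in P\})$. Since $Z$ is independent, $|Z|\le|A|-|P|$. Together with~\eqref{eq:Zlarge}, this proves the theorem.
\end{proof}

\subsection*{Random favorites}

Both of our algorithms have the following form. When part $j$ arrives, the algorithm computes a probability distribution on $N_j\cup\{\bot\}$. This distribution is a function of the instance revealed so far, and it \emph{does not depend on earlier random choices}. The algorithm draws a favorite $f_j$ from it using fresh randomness. It then performs a greedy step on $N_j$, with the elements in the order in which they were presented, except that $f_j$ is moved to the front if $f_j\ne\bot$.

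We call such an algorithm \emph{greedy with favorites}. For $e\in N_j$ we write $x(e)=\Pr[f_j=e]$, and we let $F$ be the set of all favorites other than $\bot$. A favorite is either selected or already spanned when its part arrives. Hence we always have
\begin{equation}\label{eq:Fspanned}
F\subseteq\spn(A).
\end{equation}

\begin{lemma}\label{lem:favorites}
Consider greedy with favorites, and suppose that $x(e)<1$ for all $e$. Then
\[
2\,\E[|A|]\;\ge\;|\OPT|+\sum_{e\in N}\frac{x(e)}{1-x(e)}\,\Pr[e\notin\spn(A)] .
\]
If each coefficient $x(e)/(1-x(e))$ is replaced by $x(e)$, the inequality holds without the assumption $x(e)<1$.
\end{lemma}

\begin{proof}
For $e\in N_j$, let $q(e)=\Pr[e\notin\spn(A^j)]$. The set $A^j$ is a function of the favorites $(f_i)_{i\ne j}$, and so it is independent of $f_j$.

Suppose that $f_j=e$ and $e\notin\spn(A^j)$. Since $A_{j-1}\subseteq A^j$, greedy selects $e$, and part $j$ is pivotal. These events are disjoint for different $e\in N_j$, so
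\[
\E[|P|]\;\ge\;\sum_{e\in N}x(e)\,q(e).
\]
Next, suppose that $e\in N_j$ and $e\notin\spn(A)$. Then $f_j\ne e$ by~\eqref{eq:Fspanned}, and $e\notin\spn(A^j)$ by Lemma~\ref{lem:monotone}. These two events are independent, so
\[
\Pr[e\notin\spn(A)]\;\le\;(1-x(e))\,q(e)\;\le\;q(e).
\]
Both statements of the lemma follow by substituting these bounds into Theorem~\ref{thm:pivotal} and taking expectations.
\end{proof}

\section{An algorithm with two candidates per part}\label{sec:simple}

We now prove Theorem~\ref{thm:simple}. Besides its solution, the algorithm maintains an independent set $B$ of \emph{candidates}, which is initially empty. When part $N_j$ arrives, it does the following.
\begin{enumerate}
\item Scan $N_j$, adding to $B$ every element that keeps $B$ independent. Stop as soon as two elements have been added.
\item Toss a fair coin. On heads, let $f_j$ be the first element added in Step~1, and on tails the second. If that element does not exist, let $f_j=\bot$.
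\item Perform a greedy step on $N_j$ with favorite $f_j$.
\end{enumerate}
Steps~1 and~3 each make at most one query per element. The set $B$ does not depend on the coins. So this is an instance of greedy with favorites, with $x(e)=1/2$ for the elements of the final set $B$ and $x(e)=0$ for all others.

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
At most $|B|/2$ parts contribute two elements to $B$. Every other part is scanned completely in Step~1, and is therefore contained in $\spn(B)$. As $\OPT$ has at most $|B|$ elements in $\spn(B)$, we get $|\OPT|\le|B|+|B|/2$, that is,
\[
|B|\ge\tfrac23|\OPT| .
\]
Since $B$ is independent, at most $|A|$ of its elements lie in $\spn(A)$. Lemma~\ref{lem:favorites} thus gives
\[
2\,\E[|A|]\;\ge\;|\OPT|+\E\big[|B\setminus\spn(A)|\big]\;\ge\;|\OPT|+|B|-\E[|A|] .
\]
Hence $3\,\E[|A|]\ge\frac53|\OPT|$.
\end{proof}

\section{A generalized algorithm based on water-filling}\label{sec:general}

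In Section~\ref{sec:simple}, a part that is spanned by $B$ gets no favorite. We now use several layers of candidates, so that such a part can place its candidates in a later layer. This also improves the analysis in a second way. The favorites from early layers force $\spn(A)$ to extend beyond the span of a later layer, and this limits how much of the later layer $A$ can span.

Fix an integer $D\ge1$. The algorithm maintains independent sets $B_0,\dots,B_{D-1}$, called \emph{layers}, which are initially empty. Each part has $D$ \emph{tokens}, which are initially blank. When part $N_j$ arrives, the algorithm does the following.
\begin{enumerate}
\item For $\ell=0,\dots,D-1$ in this order, scan $N_j$. Whenever an element $e\notin\spn(B_\ell)$ is found, add $e$ to $B_\ell$ and write $e$ on a blank token of the part. End this whole step as soon as no blank token remains.
\item Pick one of the $D$ tokens of the part uniformly at random. Let $f_j$ be the element written on it, or $\bot$ if it is blank.
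\item Perform a greedy step on $N_j$ with favorite $f_j$.
\end{enumerate}
The algorithm makes at most $D+1$ queries per element. The layers do not depend on the random choices, so this is again greedy with favorites. From now on $B_\ell$ denotes the final content of layer $\ell$, and $b_\ell=|B_\ell|$. An element may belong to several layers, and
\begin{equation}\label{eq:x}
x(e)=\frac{|\{\ell: e\in B_\ell\}|}{D}.
\end{equation}

The first lemma says that the layers are large.

\begin{lemma}\label{lem:profile}
Let $\rho=D/(D+1)$. For every $\ell\in\{0,\dots,D-1\}$,
\[
\sum_{m=0}^{\ell}b_m\;\ge\;|\OPT|\cdot\sum_{m=0}^{\ell}\rho^{m+1}.
\]
\end{lemma}

\begin{proof}
Let $s_\ell=b_0+\dots+b_\ell$ and $s_{-1}=0$. If Step~1 completes the scan of a part for layer $\ell$, then this part is contained in $\spn(B_\ell)$. Otherwise, the part has spent all of its $D$ tokens on layers $0,\dots,\ell$. There are at most $s_\ell/D$ parts of the second kind, and $\OPT$ has at most $b_\ell$ elements in $\spn(B_\ell)$. Therefore
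\[
|\OPT|\;\le\;b_\ell+\frac{s_\ell}{D}\;=\;s_\ell-s_{\ell-1}+\frac{s_\ell}{D}.
\]
This says that $s_\ell\ge\rho\,(|\OPT|+s_{\ell-1})$, and the lemma follows by induction on $\ell$.
\end{proof}

The second lemma bounds the joint rank of one layer and the favorites. We prove it in the next subsection.

\begin{lemma}\label{lem:rank}
Let $c=e^{-1/D}$. For every $\ell\in\{0,\dots,D-1\}$,
\[
\E[r(F\cup B_\ell)]\;\ge\;c^{\ell}\,b_\ell+(1-c)\sum_{m=0}^{\ell-1}c^m\,b_m .
\]
\end{lemma}

We first show how these two lemmas imply our main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By the second statement of Lemma~\ref{lem:favorites} and by~\eqref{eq:x},
\[
2\,\E[|A|]\;\ge\;|\OPT|+\frac1D\sum_{\ell=0}^{D-1}\E\big[|B_\ell\setminus\spn(A)|\big].
\]
By~\eqref{eq:Fspanned}, for every $\ell$ we have
\[
r(F\cup B_\ell)\;\le\;r(A\cup B_\ell)\;\le\;|A|+|B_\ell\setminus\spn(A)| .
\]
We combine the last two inequalities, apply Lemma~\ref{lem:rank}, and collect the coefficient of each $b_m$. This gives
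\begin{equation}\label{eq:three}
3\,\E[|A|]\;\ge\;|\OPT|+\frac1D\sum_{\ell=0}^{D-1}\E[r(F\cup B_\ell)]
\;\ge\;|\OPT|+\frac1D\sum_{m=0}^{D-1}\omega_m b_m ,
\end{equation}
where
\[
\omega_m=c^m\big(1+(1-c)(D-1-m)\big).
\]
The weights $\omega_0,\dots,\omega_{D-1}$ are positive and non-increasing. Hence $\sum_m\omega_mb_m$ is a nonnegative combination of the prefix sums bounded in Lemma~\ref{lem:profile}, and so
\begin{equation}\label{eq:abel}
\sum_{m=0}^{D-1}\omega_mb_m\;\ge\;|\OPT|\cdot\sum_{m=0}^{D-1}\omega_m\,\rho^{m+1}.
\end{equation}

It remains to estimate the last sum. Let $y_m=(m+1)/D$ and $g(y)=(2-y)e^{-2y}$. Both $c^m$ and $\rho^{m+1}$ are at least $e^{-y_m}$. Moreover, $1-c\ge\frac1D\big(1-\frac1{2D}\big)$ and $D-1-m=D(1-y_m)$. Therefore
\[
\omega_m\,\rho^{m+1}\;\ge\;\Big(1-\frac1{2D}\Big)\,g(y_m).
\]
The function $g$ is positive and decreasing on $[0,1]$, with $g(0)=2$ and
\[
J:=\int_0^1g(y)\,dy=\frac{3-e^{-2}}4<1 .
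\]
Its right Riemann sum with step $1/D$ is thus at least $J-2/D$. We conclude that
\[
\frac1D\sum_{m=0}^{D-1}\omega_m\,\rho^{m+1}\;\ge\;\Big(1-\frac1{2D}\Big)\Big(J-\frac2D\Big)\;\ge\;J-\frac3D .
\]
Together with~\eqref{eq:three} and~\eqref{eq:abel}, this yields
\[
\E[|A|]\;\ge\;\Big(\frac{1+J}{3}-\frac1D\Big)|\OPT|\;=\;\Big(\frac{7-e^{-2}}{12}-\frac1D\Big)|\OPT| .
\]
Since $(7-e^{-2})/12>0.57205$, the ratio exceeds $0.572$ for $D=20000$.
\end{proof}

\subsection*{Proof of Lemma~\ref{lem:rank}}

The set $F$ is obtained by drawing exactly one token from each part. We compare it with a set $R$ for which the tokens are drawn independently of each other. For every part, draw a Poisson number of its tokens, with mean $1$, uniformly and with replacement. Let $R$ be the set of elements written on the drawn tokens. We claim that
\begin{equation}\label{eq:poisson}
\E[r(F\cup B_\ell)]\;\ge\;\E[r(R\cup B_\ell)] .
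\end{equation}

To see this, fix a part and a set $X\subseteq N$. Let $h(k)$ be the expected rank of $X$ together with the elements on $k$ independent uniformly random tokens of this part. By submodularity of $r$, the increments $h(k+1)-h(k)$ are non-increasing in $k$. Hence, for all integers $k\ge0$,
\[
h(k)\;\le\;h(1)+(k-1)\big(h(1)-h(0)\big).
\]
For a random $K$ with mean $1$, it follows that $\E[h(K)]\le h(1)$. Now switch the parts from a single draw to a Poisson number of draws, one part at a time. At each switch, condition on the draws of all other parts, and let $X$ be the union of $B_\ell$ and the elements they have drawn. No switch increases the expected rank, which proves~\eqref{eq:poisson}.

In the experiment defining $R$, the numbers of times the individual tokens are drawn are independent Poisson variables with mean $1/D$. Let $R_m\subseteq B_m$ be the set of elements on the drawn tokens that were written for layer $m$. Then the sets $R_m$ are mutually independent, and $R_m$ contains each element of $B_m$ independently with probability $1-c$.

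Next, we claim that for every fixed $X\subseteq N$,
\begin{equation}\label{eq:step}
\E[r(X\cup R_m)]\;\ge\;c\cdot r(X)+(1-c)\,b_m .
\end{equation}
Indeed, extend a basis of $X$ to a basis of $X\cup B_m$ by adding a set $Y\subseteq B_m$. Then $|Y|=r(X\cup B_m)-r(X)\ge b_m-r(X)$, and $r(X\cup R_m)\ge r(X)+|Y\cap R_m|$. Taking expectations gives~\eqref{eq:step}.

Finally, we add the sets $R_m$ to $B_\ell$ in decreasing order of $m$. Let $X_\ell=B_\ell$, and let $X_m=X_{m+1}\cup R_m$ for $m=\ell-1,\dots,0$. Since $R_m$ is independent of $X_{m+1}$, inequality~\eqref{eq:step} gives
\[
\E[r(X_m)]\;\ge\;c\,\E[r(X_{m+1})]+(1-c)\,b_m .
\]
Unrolling this recursion from $r(X_\ell)=b_\ell$, we obtain
\[
\E[r(X_0)]\;\ge\;c^\ell\,b_\ell+(1-c)\sum_{m=0}^{\ell-1}c^m\,b_m .
\]
As $X_0\subseteq R\cup B_\ell$, the lemma follows from~\eqref{eq:poisson}. \qed

\appendix

\section{Specific settings}\label{app:settings}

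Each of the following problems reduces to OMI without loss, and so admits a $0.572$-competitive algorithm by Theorem~\ref{thm:main}.

\subsection{Matching with submodular capacities}

Let $U$ be a set of offline vertices, and let $f\colon2^U\to\mathbb{Z}_{\ge0}$ be monotone and submodular with $f(\varnothing)=0$. Online vertices arrive with their neighbourhoods in $U$, and each may be assigned to one neighbour. At most $f(S)$ online vertices may be assigned to any set $S\subseteq U$. The sets of edges that respect these capacities are the independent sets of a matroid~\cite{Sch03}, and the edges at each online vertex form a part. This setting includes laminar capacities, and it includes the matroid-constrained matching of~\cite{WW16} with no small-bids assumption.

\subsection{Parts with larger capacities}

Suppose that up to $k_i$ elements may be selected from $N_i$. Replace every element of $N_i$ by $k_i$ parallel copies, and present $k_i$ consecutive parts, each containing one copy of every element of $N_i$. An independent set contains at most one copy of each element. Hence the solutions of the two instances correspond to each other and have the same sizes.

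\end{document}
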